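# The Deconfinement Transition in Weakly Coupled Large $N$ $\mathcal N=4$ Yang-Mills Theory is of First Order

Claude

*Autonomous unpublished manuscript*

**Abstract.** We show that the large $N$ $\mathcal N=4$ supersymmetric Yang-Mills theory on $S^3$ deconfines at weak 't Hooft coupling through a first order transition, strictly below its Hagedorn temperature. The order of the transition is decided by the sign of the quartic coefficient $b$ in the effective action for the Polyakov loop, which depends on three-loop vacuum diagrams. We compute $b$ in closed form and find $b\simeq-1.481\times10^{-3}\lambda^2$. It remains negative for all subcritical R-charge chemical potentials. The computation uses the twistor action on $S^1\times S^3$, which reduces the three-loop diagrams to two elementary integrals. The same diagrams reproduce the order $\lambda^2$ Hagedorn temperature known from integrability, and the value of $b$ implied by the non-planar two-loop dilatation operator in the $SU(2)$ sector.

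## 1. Introduction

The deconfinement transition of the large $N$ $\mathcal N=4$ supersymmetric Yang-Mills (SYM) theory on $S^3$ is understood at both ends of the range of the 't Hooft coupling $\lambda$. At strong coupling it is the Hawking-Page transition, which is of first order and lies far below the Hagedorn temperature $T_H$ [2]. At $\lambda=0$ it occurs exactly at $T_H$ [1,3]. The free theory is degenerate, however. Its Polyakov loop $u_1$ has a flat potential at $T_H$, so an arbitrarily weak interaction can change the order of the transition.

Aharony, Marsano, Minwalla, Papadodimas and Van Raamsdonk [1] showed that the flat direction is lifted by a term $b|u_1|^4$ of order $\lambda^2$. If $b<0$ there is a first order transition below $T_H$. If $b>0$ there are two continuous transitions with a new phase between them, and the phase diagram should contain a tri-critical point. They left the sign of $b$ undetermined.

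The question was later settled for some simpler theories. The transition is of first order in pure Yang-Mills theory on $S^3$ [4] and in the plane wave matrix model [5], and of second order in pure Yang-Mills theory on $S^2$ [6]. For $\mathcal N=4$ SYM the partition function is known to order $\lambda$ [7,8], and integrability gives $T_H$ at any coupling [9]. These results do not determine $b$, which enters the low temperature partition function only at relative order $1/N^2$. To our knowledge its sign has remained unknown.

In this paper we compute it. Take a sphere of unit radius, and let $g^2=\lambda/16\pi^2$, $\beta_0=2\ln(2+\sqrt3)$ and $x_0=e^{-\beta_0}=7-4\sqrt3$. We find

$$
b=-36\beta_0\left[(7\sqrt3-12)\beta_0-12\ln(1-x_0^2)\right]g^4\simeq-36.94\,g^4 . \tag{1.1}
$$

The transition is therefore of first order. It occurs at a temperature $T_c$ given by

$$
\frac{T_H-T_c}{T_H}=\frac{|b|}{6\beta_0}+O(g^6)\simeq2.337\,g^4 . \tag{1.2}
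$$

We also obtain $b$ for arbitrary R-charge chemical potentials $|\mu_i|<1$, and show that it is always negative.

Our starting point is the twistor action [10,11], whose flat space Feynman rules for Lagrangian insertions were worked out in [12]. In these rules a three-loop vacuum diagram has only two vertices. The thermal circle is introduced by images. The usual axial gauge then becomes singular, and the main technical step is to repair it. After this, each diagram is a constant times a one-loop box integral with collinear external points.

The derivation is a perturbative field theory computation. It takes the twistor action and its flat space rules as given, in the form stated in §2.2. Its only normalization constant is fixed at order $\lambda$, so the order $\lambda^2$ comparisons in §5 involve no free parameters.

We review the background in §2, derive the thermal Feynman rules in §3, and evaluate the diagrams in §4. In §5 we compare with known results. In §6 we determine the phase structure, and §7 contains a discussion. One cancellation is verified in an appendix.

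## 2. Background

### 2.1. The effective action for the holonomy

We study ${\rm Tr}\,e^{-\beta(H-\sum_i\mu_iJ_i)}$ with $|\mu_i|<1$. Let $\nu_A$, $A=1,\dots,4$, be the combinations $\frac12(\pm\mu_1\pm\mu_2\pm\mu_3)$ with an even number of minus signs, and define

$$
x=e^{-\beta},\qquad f_A=-\sqrt x\,e^{\beta\nu_A},\qquad \bar f_A=x/f_A .
$$

The minus sign makes the fermions antiperiodic. Note that $\prod_Af_A=x^2$. We will use

$$
\Pi_n=\frac{\prod_A(1-f_A^n)}{(1-x^n)^2},\qquad
\bar\Pi_n=\frac{\prod_A(1-\bar f_A^n)}{(1-x^n)^2},\qquad
d_n=x^{-n/2}-x^{n/2}, \tag{2.1}
$$

and drop the index when $n=1$. Both $\Pi_n$ and $\bar\Pi_n$ are even in $n$. The elementary symmetric polynomials of the $f_A$ and of the $\bar f_A$ are denoted by $e_k$ and $\bar e_k$. They obey $\bar e_2=e_2$ and $e_3=x\bar e_1$.

Let $U$ be the thermal holonomy and $u_n={\rm tr}\,U^n/N$. Including the Haar measure, the free theory has [1,3]

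$$
S_{\rm eff}=N^2\sum_{n\ge1}\frac{1-z_n}{n}|u_n|^2,\qquad
1-z_n=\Pi_n\left[\sum_A\frac1{1-f_A^n}-\frac{3-x^n}{1-x^n}\right]. \tag{2.2}
$$

Here $z_n$ is the usual sum over single-particle states, with a sign $(-1)^{n+1}$ for fermions. The free Hagedorn temperature is given by $z_1=1$, that is

$$
\sum_A\frac1{1-f_A}=\frac{3-x}{1-x}. \tag{2.3}
$$

Every single-particle state has Boltzmann weight less than one, so $z_n<1$ for $n\ge2$ at this temperature.

The terms that control the transition at weak coupling are [1]

$$
\frac{S_{\rm eff}}{N^2}=m_1^2|u_1|^2+\frac{1-z_2}{2}|u_2|^2-2\beta g^2J\,(u_1^2u_{-2}+c.c.)-2\beta g^4Q\,|u_1|^4+\cdots . \tag{2.4}
$$

Eliminating $u_2$ leaves $m_1^2|u_1|^2+b|u_1|^4$, with

$$
b=-g^4\left[2\beta Q+\frac{8\beta^2J^2}{1-z_2}\right]. \tag{2.5}
$$

We need $J$ at two loops and $Q$ at three loops. In the three-loop diagrams we may impose (2.3) and set $u_n=0$ for $|n|\ge2$.

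### 2.2. The twistor action

Write a supertwistor as $Z=(\sigma,\omega,\chi^A)$. A point $(X,\theta)$ of Euclidean chiral superspace corresponds to the line $\omega=X\sigma$, $\chi^A=\theta^A\sigma$, where $X$ is a $2\times2$ matrix with $\det X=|X|^2$.

Perturbative $\mathcal N=4$ SYM is equivalent to holomorphic Chern-Simons theory for a $(0,1)$-form $\mathcal A$, with an interaction proportional to $g^2\int d^4X\,d^8\theta\,\ln\det(\bar\partial+\mathcal A)|_{(X,\theta)}$ [10]. In the axial gauge, $\mathcal A$ has no component along the lines through a reference twistor $Z_*=(0,\omega_*,0)$. We call these lines *leaves*. The cubic vertex then drops out, and the planar rules are as follows [11,12].

- An edge joining $(X,\theta)$ to $(X',\theta')$ carries the spinor $\sigma=(X-X')^{-1}\omega_*$ and the factor $|X-X'|^{-2}\prod_A(\theta^A\sigma-\theta'^A\sigma)$.
- A vertex whose edges carry $\sigma_1,\dots,\sigma_k$ in cyclic order gives
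$$\frac{g^2}{\pi^2}\int\frac{d^4X\,d^8\theta}{\langle\sigma_1\sigma_2\rangle\cdots\langle\sigma_k\sigma_1\rangle}.$$

We call the linear form $\theta^A\sigma-\theta'^A\sigma$ a *row*. A vacuum graph with $V$ vertices needs exactly $2V$ rows, and for each $A$ the $\theta$ integrals give their determinant. All numerical constants can therefore be absorbed in $g^2$. We confirm that $g^2=\lambda/16\pi^2$ in §5.2.

As usual, a line is not contracted with itself. Graphs in which two edges join the same pair of lines vanish at separated points, because two rows coincide, and are also dropped. Any contact term left by these prescriptions is local, and the symmetries of the flat space theory allow only a redefinition of $g^2$. This would not affect $b$ at leading order.

## 3. Twistor Feynman rules at finite temperature

### 3.1. Basic set-up

The space $S^1\times S^3$ is conformal to $\mathbb R^4\setminus\{0\}$ modulo $X\to xX$. We include a small rotation $R={\rm diag}(e^{\epsilon/2},e^{-\epsilon/2})$, with $\epsilon$ imaginary, and take $\epsilon\to0$ at the end. The thermal identification is then

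$$
\gamma:\ (\sigma,\omega,\chi^A)\mapsto(R\sigma,\,x\omega,\,f_A\chi^A).
$$

It has unit Berezinian and fixes the point $Z_*$. We use coordinates $s$ and $\tau$ defined by

$$
\sigma\propto(e^{s/2},e^{-s/2}),\qquad \tau=-\beta^{-1}\ln(|\omega|/|\sigma|),
$$

so that $\gamma$ shifts $(s,\tau)$ by $(\epsilon,1)$.

An edge of winding $n$ ends on the $n$-th image $(x^nXR^{-n},f_A^n\theta^AR^{-n})$ of a vertex, and carries $U^n$ in the adjoint representation. A face whose boundary has total winding $j$ gives $Nu_j$. If $a$ precedes $c$ at a vertex, we orient the face at the corner $(a,c)$ so that its boundary leaves along $a$ and returns along $c$.

An edge may now join a vertex to one of its own images, with $n\ne0$. We call this a *loop*. Let $s$ be the coordinate of the reference spinor $X^{-1}\omega_*$ of the vertex. Expand $(1-x^nR^{-n})^{-1}$ to first order in $\epsilon$. The two ends of the loop then lie at $s+\epsilon w_n$ and $s+\epsilon w_{-n}$, and its rows are $\theta^A\sigma(s+\epsilon v_{A,n})$, where

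$$
w_n=-\frac{nx^n}{1-x^n},\qquad v_{A,n}=\frac{n}{1-f_A^n}-\frac n{1-x^n}. \tag{3.1}
$$

The remaining factor is $\Pi_n/|X|^2$. Note that $w_n-w_{-n}=n$ and $v_{A,-n}=v_{A,n}$.

When the two ends are adjacent they enclose a face $u_n$, and their bracket is $n\epsilon$. A loop therefore has a pole with coefficient $\Pi_n/(n\epsilon)$.

### 3.2. Gauge fixing

The sum over images does not converge in the axial gauge. Take $\omega_*=(1,0)$. The axial propagator is

$$
\Delta(Z,Z')=\bar\delta(\sigma,\sigma')\,\frac{\bar\delta(\omega^2-\omega'^2)\,\delta^4(\chi-\chi')}{\omega^1-\omega'^1}.
$$

As $\omega',\chi'\to0$ it tends to $\bar\delta(\sigma,\sigma')\Omega(Z)$, where $\Omega=\bar\delta(\omega^2)\delta^4(\chi)/\omega^1$. This is the analogue of the failure of the temporal gauge at finite temperature. We cure it by treating the gauge transformations that depend only on $(\sigma,\tau)$ separately. Write

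$$
\mathcal A=\hat{\mathcal A}+h(\sigma,\tau)\,\bar\partial\tau+B(\sigma,\tau)\,\Omega ,
$$

with $B$ chosen so that $\hat{\mathcal A}$ does not mix with $h$ in the quadratic action. We impose three conditions.

1. $\hat{\mathcal A}$ has no component along the leaves.
2. Its $d\bar\sigma$ component averages to zero on each circle $\omega^2=\chi=0$ at fixed $(\sigma,\tau)$.
3. The mean of $h$ at $s=+\infty$ and $s=-\infty$ is independent of $\tau$. Its holonomy is $U$.

The first condition leaves the transformations depending on $(\sigma,\tau)$, and the second leaves those depending only on $\tau$. The Faddeev-Popov determinant of the second condition is field independent. That of the third gives the Haar measure, as in [1].

The Chern-Simons action reduces to a kinetic term for $\hat{\mathcal A}$ along the leaves, in the background $h$, plus $\int{\rm tr}\,B\,\bar\partial h\wedge d\tau$. The propagator of $\hat{\mathcal A}$ is

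$$
P=\Delta-\Theta(\tau'-\tau)\,\bar\delta(\sigma,\sigma')\,\Omega(Z)-(Z\leftrightarrow Z'), \tag{3.2}
$$

dressed by the Wilson line of $h$ between $\tau$ and $\tau'$ at fixed $\sigma$. Here $\Theta$ is the step function, and we take $\Theta(0)=0$. Integrating $\Delta$ over $\omega^1$ by Cauchy's theorem shows that the two subtractions enforce condition 2 and the absence of mixing. The image sum of $P$ converges exponentially.

The propagator between $B$ and $h$ is $\delta(\tau-\tau')\varphi(s-s')$, where

$$
\varphi(s)=\tfrac12\coth(s/2)
$$

is the Cauchy kernel selected by condition 3.

Finally, $\hat{\mathcal A}$ and the ghosts form *closed loops*. A closed loop of winding $n\ge1$ must lie on a leaf that $\gamma^n$ maps to itself. There are two such leaves, at $\omega^2=\chi=0$ and $s=\pm\infty$. As in the Atiyah-Bott fixed point formula [13], the antiholomorphic Jacobians cancel between $\hat{\mathcal A}$ and the ghosts. What remains is minus the character of the holomorphic functions near the leaf, with the modes independent of $\omega$ and $\chi$ omitted. The weight of the closed loop is thus $z_n^\pm/n$, with

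$$
z_n^\pm=\frac1{1-e^{\mp n\epsilon}}\left[1-\frac{\prod_A(1-f_A^ne^{\mp n\epsilon/2})}{(1-x^ne^{\mp n\epsilon/2})^2}\right]. \tag{3.3}
$$

As $\epsilon\to0$ we have $z_n^++z_n^-\to z_n$, which reproduces (2.2).

### 3.3. Summing over soft legs

From now on "edge" means the $\Delta$ term of (3.2). The other terms, and the $Bh$ propagator, attach to a vertex through $\Omega$. In each case the attachment is at the reference spinor of the vertex, with row $\theta^A\sigma(s)$ and factor $1/|X|^2$. We call it a *soft leg*. A vertex has at most one, since two would have the same row.

A soft leg can end in three ways:

- as a *tail*, from the subtraction in (3.2), on a vertex at larger $\tau$;
- as a *Coulomb line* on a propagator that crosses the same value of $\tau$;
- as a Coulomb line on a closed loop.

Consider a soft leg inside a face of winding $j$. Lift the boundary of the face to a path from the vertex, placed at $\tau=0$, to its $j$-th image. Along this path the spinor coordinate $s'$ is constant on propagators and jumps at corners. A soft leg from the $m$-th image of the vertex to a point of the path splits the face into $u_mu_{j-m}$. Put $\hat\varphi=\varphi(s+m\epsilon-s')$.

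Inserting a spinor $s$ into a corner $(a,c)$ multiplies the vertex by the soft factor

$$
\frac{\langle ac\rangle}{\langle as\rangle\langle sc\rangle}=\varphi(s-s_c)-\varphi(s-s_a).
$$

Hence the tails add up to $\int\Theta(\tau-m)\,d\hat\varphi$ along the path. The Coulomb lines add up to $\int\hat\varphi\,d\Theta(\tau-m)$. The sum is a total derivative, and equals

$$
-\Theta(j-m)\,\varphi\big((j-m)\epsilon\big)-\Theta(-m)\,\varphi(m\epsilon).
$$

This is a term $-\varphi(n\epsilon)\,u_nu_{j-n}$ for each $n\ne0$.

A closed loop enclosing a face $u_n$ crosses each value of $\tau$ a net $-n$ times, and $\varphi(s\mp\infty)=\mp\frac12$. By (3.3) it contributes

$$
\tfrac12\,{\rm sgn}(n)\,(z_{|n|}^+-z_{|n|}^-)=\varphi(n\epsilon)-\frac{\Pi_n}{n\epsilon}+O(\epsilon). \tag{3.4}
$$

All endings of the soft leg together therefore give a *point insertion*. This is a single leg at $s$, which replaces $u_j$ by $u_nu_{j-n}$ with coefficient

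$$
-\Pi_n/(n\epsilon),\qquad n\ne0 . \tag{3.5}
$$

It cancels the pole of the loop found in §3.1.

### 3.4. Two soft legs in the same face

One further term arises when soft legs from two vertices lie in the same face. Let the path start at vertex 1, with $\tau=0$ and reference spinor $s_1$. Let it pass vertex 2 at $\tau=\tau_2$, with reference spinor $s_2$. Define

$$
\Theta_m=\Theta(\tau_2-m),\qquad \psi_m=\varphi(s_1+m\epsilon-s_2).
$$

A point insertion at vertex 2 changes the winding of the face by $-n$ without moving the path. The total derivative for leg 1 is therefore interrupted at vertex 2. If the insertion has coefficient $c_n$, this leaves

$$
c_n\,(\Theta_m\psi_m-\Theta_{m+n}\psi_{m+n})\;u_nu_mu_{j-n-m}. \tag{3.6}
$$

Exchanging the roles of the vertices gives the same expression with $\Theta\to1-\Theta$. With $c_n$ given by (3.5), the two add up to $c_n(\psi_m-\psi_{m+n})\to\Pi_n\varphi'(s_1-s_2)$. Thus, besides two independent point insertions, there is an *exchange term*

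$$
-\frac{\Pi_n}{\langle\sigma_1\sigma_2\rangle^2}\;u_nu_mu_{j-n-m},\qquad n\ne0,\quad m\in\mathbb Z . \tag{3.7}
$$

It multiplies the soft factors at the reference spinors $\sigma_1$ and $\sigma_2$. In appendix A we show that all other terms with two soft legs are proportional to $1-z_n$. They vanish for $n=\pm1$ by (2.3).

### 3.5. Graphs that vanish as $\epsilon\to0$

Call a row *local* if it comes from a loop or a soft leg. A vertex can have at most two local rows. If it has two, they agree up to $O(\epsilon)$, and the four determinants give $\epsilon^4$.

Inverse powers of $\epsilon$ at such a vertex come from brackets between nearby ends, or from its closed loop. There are four of them only if the vertex forms a complete one-vertex graph. There are at most three if it has a further leg, or if its soft leg ends elsewhere. There are at most two if both happen.

Now consider a two-vertex graph in which one vertex has two local rows.

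- If two edges join the vertices, the graph is $O(\epsilon)$.
- If one edge joins them, this vertex is $O(\epsilon)$ and the other has a simple pole. The pole cancels among the loop, tail and closed loop of the second vertex, unless the soft leg of the first ends on one of these. In that case the first vertex is $O(\epsilon^2)$.
- If no edge joins them, the graph is connected through a soft leg, and is again $O(\epsilon)$.

The poles of the remaining brackets are integrable, and $P$ decays exponentially, so these graphs drop out of the integrals as well. At three loops we are left with graphs having at most one local row at each vertex.

## 4. Evaluation of $S_{\rm eff}$

In every graph the overall position is integrated over a fundamental domain. This gives $\int d^4X/(\pi^2|X|^4)=2\beta$, and allows us to put the first vertex at $X=1$.

### 4.1. Two loops

There is one vertex. It carries either two loops, or a point insertion of winding $m$ and a loop of winding $n$. Using (3.1) and (3.5), these graphs equal

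$$
F(m,n)=\frac{\Pi_m\Pi_n\prod_A(v_{A,m}-v_{A,n})}{mn\,(w_{-m}-w_n)(w_{-n}-w_m)},\qquad
G(m,n)=\frac{\Pi_m\Pi_n\prod_Av_{A,n}}{mn\,w_nw_{-n}}=\frac nm\,\frac{\Pi_m\bar\Pi_n}{d_n^2}.
$$

Their contribution to $-S_{\rm eff}$ is

$$
2\beta g^2N^2\sum_{m,n\ne0}\left[\tfrac12F(m,n)+G(m,n)\right]u_mu_nu_{-m-n}.
$$

The term $F(n,-n)$ is absent, since its two edges join the same pair of lines. The terms $G(1,-1)$ and $G(-1,1)$ shift $m_1^2$ by $4\beta g^2\Pi\bar\Pi/d^2$.

For the cubic term we have $F(1,1)=0$. We also have $v_{A,1}-v_{A,2}=(f_A-x)/[(1+x)(1+f_A)]$, which gives

$$
F(1,-2)=F(-2,1)=-\Pi^2\bar\Pi\,\frac{x(1-x)^2}{2(1+x)^4}.
$$

Add $G(1,1)+G(1,-2)+G(-2,1)$, and use $\prod_A(1\mp f_A)=1+e_2+x^2\mp(e_1+x\bar e_1)$. The result is

$$
J=-\frac{\Pi\bar\Pi}{d^2}\;\frac{(e_2-2x)(1+x)+2x(e_1+\bar e_1)}{(1+x)^3}. \tag{4.1}
$$

### 4.2. Three loops: general structure

Put the second vertex at $X$. At $\epsilon=0$ the spinor of an edge of winding $n$ is

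$$
(1-x^nX)^{-1}\sigma_1\;\propto\;\sigma_1-x^n|X|^2\sigma_2,\qquad \sigma_2=X^{-1}\sigma_1 .
$$

Each graph is invariant under a common $GL(2)$ transformation of its spinors. We may therefore take $\sigma_1=(1,0)$ and $\sigma_2=(0,1)$. The edge spinors are then $(1,t)$ with $t\propto x^n$, and their brackets are $t-t'$.

The rows of an edge are $(1,t;f_A^n,f_A^nt)$, after a change of sign of $\theta_2$. Local rows at the two vertices are $(1,\xi_A;0,0)$ and $(0,0;\xi'_A,1)$, with $\xi_A,\xi'_A=O(\epsilon)$.

All dependence on $X$ is now in the scalar propagators, whose poles lie on a line. For $y_1<y_2<y_3<y_4$ the box integral [14] is

$$
\int\frac{d^4X}{\pi^2}\prod_{i=1}^4\frac1{|X-y_i|^2}=-\frac{2}{y_{13}^2y_{24}^2}\left[\frac{\ln(1-\zeta)}\zeta+\frac{\ln\zeta}{1-\zeta}\right],\qquad\zeta=\frac{y_{12}y_{34}}{y_{13}y_{24}} .
$$

In terms of

$$
I_k=2\left[-\ln(1-x^k)+\frac{k\beta x^k}{1-x^k}\right]>0, \tag{4.2}
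$$

the two integrals that we need are

$$
\int\frac{d^4X/\pi^2}{|X|^2|1-X|^2|1-x^kX|^2}=\frac{I_k}{x^k},\qquad
\int\frac{d^4X/\pi^2}{|1-x^{-1}X|^2|1-X|^2|1-xX|^2}=\frac{I_1-I_2}{d^2}. \tag{4.3}
$$

Next, combine a loop of winding $n=\pm1$ with the point insertion (3.5). The poles cancel, leaving the first derivative of the graph with respect to the displacements (3.1). The displacement has a component along the reference spinor, but this contributes in proportion to $\sum_Av_A-w_1-w_{-1}$, where $v_A=v_{A,1}$. That combination vanishes by (2.3).

In a corner $(a,c)$ of vertex 1, the combined insertion therefore acts on the product of determinants as

$$
\frac{\Pi}{n}\left(\frac1{t_a}-\frac1{t_c}\right)\left(\frac{w_n}{t_a}+\frac{w_{-n}}{t_c}+\sum_Av_A\frac{\partial}{\partial\xi_A}\right)_{\xi=0}. \tag{4.4}
$$

At vertex 2 we replace $t$ by $1/t$ and $\xi$ by $\xi'$. The insertion turns $u_j$ into $u_nu_{j-n}$. We call it *aligned* if $n$ and $j$ have the same sign.

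We want the graphs whose faces are $(1,-1,0,0)$, which correct $m_1^2$, and those whose faces are $(1,1,-1,-1)$, which give $Q$. With four edges between the vertices, either choice forces two edges to have equal winding, so these graphs vanish. This leaves graphs with two or three edges.

### 4.3. Graphs with two edges

Let the windings be $k$ and $0$, and choose $t=x^{k/2}$ and $x^{-k/2}$. Up to a sign, the determinant for each $A$ is

$$
x^{-k/2}\left[(f_A^k-x^k)+x^{k/2}(1-f_A^k)(\xi_A+\xi_A')-(1-f_A^kx^k)\,\xi_A\xi_A'\right].
$$

Its logarithm has the expansion ${\rm const}+p_A(\xi_A+\xi'_A)-r_A\xi_A\xi'_A$, with

$$
p_A=\frac{x^{k/2}(1-f_A^k)}{f_A^k-x^k},\qquad r_A=\frac{f_A^k(1-x^k)^2}{(f_A^k-x^k)^2}.
$$

At $\xi=\xi'=0$ the four determinants give $(1-x^k)^2\bar\Pi_k$, and the two vertices give $d_k^{-4}$. Together with (4.3), the graph before insertions equals

$$
\bar\Pi_kI_k/d_k^2 . \tag{4.5}
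$$

Its faces have windings $j=\pm k$. Inserting windings $n_1,n_2$ into faces $j_1,j_2$ gives

$$
{\rm sgn}(n_1j_1n_2j_2)\;\Pi^2\bar\Pi_kI_k\Big[\ell_1\ell_2-\sum_Av_A^2r_A\Big],\qquad
\ell=w_nx^{-j/2}+w_{-n}x^{j/2}+\sum_Av_Ap_A . \tag{4.6}
$$

Only $k=1$ and $k=2$ can produce the required faces. Below we put $\rho=(1+x)/(1-x)$.

**The case $k=1$.** Here $v_Ap_A=1/d$ and $v_A^2r_A=f_A/(1-f_A)^2$. An aligned insertion has $\ell=2/d$, and the other has $\ell=2/d-d$.

To simplify (4.6), let $W(y)=y^{-2}\prod_A(1-yf_A)$ and $\vartheta=y\partial_y$, evaluated at $y=1$. Condition (2.3) says $\vartheta W/W=-\rho$. Also $\vartheta^2\ln W=-\sum_Af_A/(1-f_A)^2$ and $4/d^2=\rho^2-1$. Hence

$$
\Pi\left[\frac4{d^2}-\sum_A\frac{f_A}{(1-f_A)^2}\right]=\frac{\vartheta^2W-W}{(1-x)^2}=\frac{3+3x^2-e_2}{(1-x)^2}=3-\kappa ,
$$

where

$$
\kappa=\kappa_1+\kappa_2+\kappa_3,\qquad \kappa_i=\frac{\sinh^2(\beta\mu_i/2)}{\sinh^2(\beta/2)} . \tag{4.7}
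$$

Two aligned insertions therefore give $\Pi\bar\Pi(3-\kappa)I_1$. One insertion of each kind gives $\Pi\bar\Pi(2\Pi-3+\kappa)I_1$.

In the exchange term (3.7), the product of the two soft factors is $-d^2$. By (4.5), each choice of its windings gives $\Pi\bar\Pi I_1$.

**The case $k=2$.** We need an aligned insertion in each face. Define

$$
Y_A=\frac{\bar f_A-f_A}{1-x},\qquad M_A=\frac{f_A}{1-f_A}+\frac1{1+\bar f_A}=\frac{\rho}{1+Y_A}.
$$

Then $v_A^2r_A=M_A^2$ and $v_Ap_A=1/(1-x)-1/(1+\bar f_A)$. Condition (2.3) gives $\ell=2\rho-\sum_AM_A$. Since $\Pi\bar\Pi_2=\bar\Pi\rho^{-2}\prod_A(1+Y_A)$, the graph equals $\Pi\bar\Pi I_2$ times

$$
\prod_A(1+Y_A)\left[\Big(2-\sum_A\frac1{1+Y_A}\Big)^2-\sum_A\frac1{(1+Y_A)^2}\right]=4E_4-2E_2-2E_1 .
$$

Here $E_k$ are the elementary symmetric polynomials of the $Y_A$. Note that $E_1=\Pi-\bar\Pi$.

### 4.4. Graphs with three edges

The three windings must be distinct, and the two faces without an insertion must have winding $\pm1$. So the windings are $-1,0,1$, and there is an aligned insertion in the face of winding $\pm2$. With $t=x^{-1},1,x$ and the insertion at vertex 1, the determinant is

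$$
\pm\frac{(1-f_A)(1-x)}{f_Ax}\left[(f_A-x)+\xi_A(1-f_Ax)\right].
$$

At $\xi=0$ the product over $A$ is $d^8\Pi\bar\Pi$. The two vertices have opposite cyclic orders, and give $-1/(d^4d_2^2)$. Using (2.3), the insertion (4.4) equals

$$
\Pi d_2\left[-\rho+\sum_A\frac{1-f_Ax}{(1-x)(1-f_A)}\right]=2\Pi\rho\,d_2=\frac{2\Pi d_2^2}{d^2}.
$$

Multiplying by the second integral in (4.3), we obtain $-2\Pi^2\bar\Pi(I_1-I_2)$.

### 4.5. Summary of the three-loop terms

We count the placements of the insertions with labelled vertices, and divide by $2!$. For the exchange term in the face $j=\pm1$, the triple $(n,m,j-n-m)$ is $(j,0,0)$ in the quadratic term. In the quartic term it is any of the three orderings of $(j,j,-j)$.

The contributions to $-S_{\rm eff}$, in units of $2\beta g^4N^2\Pi\bar\Pi$, are as follows.

| Graph | Value | Number in $\lvert u_1\rvert^2$ | Number in $\lvert u_1\rvert^4$ |
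|---|---|---|---|
| $k=1$, both aligned, opposite faces | $(3-\kappa)I_1$ | 1 | 0 |
| $k=1$, both aligned, same face | $(3-\kappa)I_1$ | 0 | 1 |
| $k=1$, one aligned, same face | $(2\Pi-3+\kappa)I_1$ | 0 | 2 |
| $k=1$, exchange term | $I_1$ | 1 | 3 |
| $k=2$ | $(4E_4-2E_2-2E_1)I_2$ | 0 | 1 |
| three edges | $-2\Pi(I_1-I_2)$ | 0 | 2 |

Adding them, we find

$$
m_1^2=1-z_1+4\beta g^2\,\frac{\Pi\bar\Pi}{d^2}-2\beta g^4\,\Pi\bar\Pi\,(4-\kappa)I_1, \tag{4.8}
$$

$$
Q=\Pi\bar\Pi\Big\{\kappa\,I_1+\big[2(\Pi+\bar\Pi)+4E_4-2E_2\big]I_2\Big\}. \tag{4.9}
$$

Equations (2.5), (4.1) and (4.9) give $b$ for all chemical potentials.

## 5. Comparison with known results

A first check is the symmetry $\mu_i\to-\mu_i$, which exchanges $f_A$ and $\bar f_A$. The twistor action is chiral, and individual graphs violate this symmetry. The sums (4.1), (4.8) and (4.9) respect it.

### 5.1. The Hagedorn temperature

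Set $\mu_i=0$ and $y=\coth(\beta/4)$. Then $\Pi=\bar\Pi=y^2$, and (4.8) becomes

$$
m_1^2=\tfrac12y(3-y^2)+\tfrac14g^2\beta\,y^2(1-y^2)^2-72\beta g^4I_1 .
$$

At $\beta=\beta_0$ we have $y^2=3$. The first term has first and second $\beta$-derivatives $3/2$ and $-3\sqrt3/2$. The coefficient of $g^2$ equals $3\beta_0$, and its derivative is $3-4\sqrt3\beta_0$. Also $I_1=-2\ln(1-x_0)+(2/\sqrt3-1)\beta_0$. Solving $m_1^2=0$ gives

$$
T_H=\frac{1+2g^2}{\beta_0}+g^4\left[48-\frac{86}{\sqrt3}+\frac{96\ln(1-x_0)}{\beta_0}\right]+O(g^6). \tag{5.1}
$$

The $g^2$ term is the result of Spradlin and Volovich [7]. The $g^4$ term agrees exactly with the result that Harmark and Wilhelm obtained from integrability [9]. This tests both the insertion (4.4) and the exchange term (3.7).

### 5.2. The $SU(2)$ sector

We can also test $Q$ itself. Take $x\to0$ with $\mu_3=0$, keeping $p=xe^{\beta\mu_1}$ and $q=xe^{\beta\mu_2}$ fixed. Only two scalars $Z$ and $\phi$ survive [15], and $z_1=1$ becomes $p+q=1$. In this limit

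$$
x\,\Pi\bar\Pi\to pq,\qquad \kappa\to1,\qquad xE_2\to-pq,\qquad xE_4\to0,\qquad x(\Pi+\bar\Pi)\to0 .
$$

The order $g^2$ term of $m_1^2$ becomes $4\beta g^2pq$, and

$$
J=-pq,\qquad 2\beta Q=4pq(1+2pq)\,\beta+4pq(1+4pq)\,\beta^2 . \tag{5.2}
$$

The dilatation operator of this sector is known at finite $N$ [16]. It is $D_0+(g^2/N)D_2+(g^2/N)^2D_4$, with

$$
D_2=-2:\!{\rm tr}[\phi,Z][\check\phi,\check Z]\!:,
$$

$$
D_4=-2\sum_{Y=Z,\phi}:\!{\rm tr}[[\phi,Z],\check Y][[\check\phi,\check Z],Y]\!:\;-\;2:\!{\rm tr}[[\phi,Z],T^a][[\check\phi,\check Z],T^a]\!: .
$$

If $U$ has eigenvalues $e^{i\alpha_i}$, the thermal contraction is $\langle Z_{ij}\check Z_{ji}\rangle=\sum_{m\ge1}p^me^{im(\alpha_i-\alpha_j)}$, and similarly for $\phi$. At first order,

$$
\frac{\langle D_2\rangle}{N^3}=2\sum_{m,l\ge1}(p^mq^l+q^mp^l)\,u_mu_{l-m}u_{-l}=4pq|u_1|^2+2pq\,(u_1^2u_{-2}+c.c.)+\cdots .
$$

The first term fixes our normalization of $g^2$, and the second confirms $J$.

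At second order there are two contributions to $|u_1|^4$.

- The planar contractions of the $Y=Z$ term of $D_4$ give $-4(p^2q+p^2q^2)N^4$, and the $T^a$ term gives nothing. Adding $p\leftrightarrow q$, the coefficient in $\langle D_4\rangle/N^4$ is $-4pq(1+2pq)$.
- In the variance of $D_2$, only the contractions with two lines between the vertices contribute. The mode $Z_{ij}$ has energy shift $2qg^2(u_1e^{-i\alpha_i}+u_{-1}e^{i\alpha_j})$, and its occupation number has variance $\sum_mmp^me^{im(\alpha_i-\alpha_j)}$. This gives $8pq^2+16p^2q^2$. Adding $p\leftrightarrow q$, the coefficient in $\langle D_2^2\rangle_c/N^4$ is $8pq(1+4pq)$.

The combination $-\beta\langle D_4\rangle+\frac12\beta^2\langle D_2^2\rangle_c$ reproduces (5.2) exactly. Every quartic graph in the table enters this comparison.

## 6. Phase structure at weak coupling

### 6.1. The sign of $b$

At $\mu_i=0$ the numerator in (4.1) is $4x(1-4\sqrt x+x)$, which vanishes at $x_0$. So $J=0$. We also have $\Pi=\bar\Pi=3$ and $\kappa=E_2=E_4=0$, so that $Q=108\,I_2$. Therefore

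$$
b=-216\,\beta_0\,I_2\,g^4 .
$$

Using $x_0^2/(1-x_0^2)=(7\sqrt3-12)/24$, this is (1.1).

For general chemical potentials, $Y_A=2\sinh(\beta\nu_A)/d$. The product formulas for $\sinh$ give

$$
E_2=-2\kappa-d^2\sum_{i<j}\kappa_i\kappa_j,\qquad
E_4=\sum_i\kappa_i^2-2\sum_{i<j}\kappa_i\kappa_j-d^2\kappa_1\kappa_2\kappa_3 .
$$

Hence

$$
4E_4-2E_2=4\Big(\kappa+\sum_i\kappa_i^2-2\sum_{i<j}\kappa_i\kappa_j\Big)+2d^2\Big(\sum_{i<j}\kappa_i\kappa_j-2\kappa_1\kappa_2\kappa_3\Big).
$$

For $|\mu_i|<1$ we have $0\le\kappa_i<1$. Then $\kappa\ge\sum_i\kappa_i^2\ge\sum_{i<j}\kappa_i\kappa_j\ge3\kappa_1\kappa_2\kappa_3$, so both brackets are non-negative. Since $f_A<0$, both $\Pi$ and $\bar\Pi$ are positive. Thus $Q>0$, and (2.5) gives

$$
b<0\qquad\text{for all }|\mu_1|,|\mu_2|,|\mu_3|<1 . \tag{6.1}
$$

### 6.2. The transition temperature

We now apply the analysis of §6.3 of [1]. Near $T_H$ the action is $m_1^2|u_1|^2+b|u_1|^4$, and positivity of the eigenvalue density requires $|u_1|\le\frac12+O(g^2)$.

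Exceeding this bound by $\delta$ requires the higher moments to be excited, at a cost of order $\delta^3$ (§5.5 of [1]). The gain is of order $g^4\delta$. The gapped saddle therefore has $|u_1|=\frac12+O(g^2)$, and its action is $m_1^2/4+b/16+O(g^6)$.

This saddle overtakes $u_1=0$ at $m_1^2=|b|/4$, where the confined phase is still locally stable. So the Polyakov loop jumps from $0$ to approximately $\frac12$ strictly below $T_H$. By (6.1) this holds at each fixed subcritical $\mu_i$, for sufficiently small $g$.

At $\mu_i=0$ we have $\partial_\beta m_1^2=3/2$, which gives (1.2). Combining this with (5.1),

$$
T_c=\frac{1+2g^2}{\beta_0}+g^4\left[120-\frac{212}{\sqrt3}+\frac{96\ln(1-x_0)+72\ln(1-x_0^2)}{\beta_0}\right]+O(g^6). \tag{6.2}
$$

Numerically, $T_c\simeq0.37966+0.75933\,g^2-5.2550\,g^4$. The coefficient of $g^4$ in $T_H$ is $-4.3676$.

## 7. Discussion and future directions

Of the two phase diagrams proposed for $\mathcal N=4$ SYM in [1], the one with $b<0$ (figure 12 there) is realized at weak coupling. No intermediate phase appears. As at strong coupling, a first order transition intervenes before the Hagedorn temperature is reached. This is also the behavior underlying the matrix model description of $AdS_5$ black holes in [17].

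Between $T_c$ and $T_H$ there is an unstable saddle at $|u_1|^2=m_1^2/2|b|$. Suppose that, as in [1], we take it to describe the microcanonical ensemble. At $\mu_i=0$ its energy above the vacuum is $E=\frac32N^2|u_1|^2$, and its entropy is

$$
S(E)=\frac{E}{T_H}+\frac{4|b|}{9N^2}E^2 .
$$

The specific heat is negative, as it is for a small black hole.

Our results are perturbative. They are consistent with a single first order line joining (6.2) to the Hawking-Page transition, but they do not exclude other structure at intermediate coupling. They also do not cover chemical potentials that approach their critical values as $g\to0$.

Two extensions seem natural. Angular velocities amount to keeping finite rotations in $\gamma$, in which case the graphs of §3.5 must be retained. At the next order in $\lambda$ there are three vertices, and the known order $\lambda^3$ term in $T_H$ [9] would again provide a check.

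## Appendix A. The remaining terms with two soft legs

We use the notation of §3.4. The path runs from vertex 1 along an edge $a$ to vertex 2, and then along an edge $c$. The two soft legs split the face into $u_nu_mu_{\tilde m}$, with $n+m+\tilde m=j$. These three labels are summed over and may be permuted.

Put $\varphi_n=\varphi(n\epsilon)$, $A_m=\varphi(s_1+m\epsilon-s_a)$ and $C_m=\varphi(s_1+m\epsilon-s_c)$. Let $[\,\cdot\,]$ equal one if its argument is true and zero otherwise. We need the addition formula

$$
\varphi(v)\big(\varphi(u+v)-\varphi(u)\big)=\tfrac14-\varphi(u+v)\varphi(u). \tag{A.1}
$$

We sum first over the endings of leg 1, and then over those of leg 2. If leg 2 is a tail, it is an ordinary part of the path, and §3.3 applies unchanged. Apart from the two point insertions and the exchange term (3.7), four contributions remain. We omit their common soft factors.

**(i)** Leg 2 ends on a closed loop, and we take the term $\varphi_n$ in (3.4). By (3.6) this gives, for $n\ne0$,

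$$
\varphi_n(\Theta_m\psi_m-\Theta_{m+n}\psi_{m+n}).
$$

**(ii)** Leg 2 is a Coulomb line on $a$ or $c$. The path then has a junction at which $\hat\varphi$ jumps but no tail can end, so this jump is missing from the total derivative. Multiplying it by the weight of the Coulomb line and using (A.1), we obtain

$$
\Theta_{m+n}\big(\Theta_n-[n\le0]\big)\big(\tfrac14-A_m\psi_{m+n}\big)-\Theta_m\big([n\ge0]-\Theta_{m+\tilde m}\big)\big(\tfrac14-C_{m+n}\psi_m\big).
$$

**(iii)** Leg 2 is a Coulomb line on the tail of leg 1. The tail can end at the start of the path, just before or just after leg 2 at vertex 2, or at the end of the path. In this order the four terms are

$$
\begin{aligned}
&-\psi_{m+n}\,[m<0]\,(A_m-\varphi_m)(\Theta_{m+n}-\Theta_n)\\
&-\psi_{m+n}\,\Theta_m\,(\psi_m-A_m)\big(\Theta_{m+n}-[n\le0]\big)\\
&-\psi_m\,\Theta_{m+n}\,(C_{m+n}-\psi_{m+n})\big([n\ge0]-\Theta_m\big)\\
&+\psi_m\,[\tilde m>0]\,(\varphi_{\tilde m}+C_{m+n})(\Theta_{m+\tilde m}-\Theta_m).
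\end{aligned}
$$

**(iv)** Both legs end on the same closed loop. Each gives a factor $\pm\frac12$, and the step functions select the possible windings $m$. The result is

$$
\tfrac14z_{|n|}\,|\Theta_m-\Theta_{m+n}| .
$$

To add these, use $\Theta_k\Theta_l=\Theta_{\max(k,l)}$. The coefficients of $A_m\psi_{m+n}$ and of $C_{m+n}\psi_m$ cancel between (ii) and (iii). The remaining terms cancel when $n=0$.

For $n\ne0$, put $M=\Theta_m\Theta_{m+n}$. After relabelling, the terms containing $\varphi$ in (i) and (iii) add up to

$$
M\varphi_n(\psi_m-\psi_{m+n})=M\big(\psi_m\psi_{m+n}-\tfrac14\big),
$$

by (A.1). The other terms in (iii) give $-M\psi_m\psi_{m+n}$. The constants in (ii) give $\frac14\big(M-|\Theta_m-\Theta_{m+n}|\big)$. Including (iv), the total is

$$
-\tfrac14\,(1-z_{|n|})\,|\Theta_m-\Theta_{m+n}|\;u_nu_mu_{\tilde m}.
$$

This vanishes when $z_1=1$ and $u_n=0$ for $|n|\ge2$, as claimed in §3.4.
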